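# On the embeddability of lamplighter groups into noncommutative $L_1$-spaces and Banach lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the lamplighter group over a finitely generated amenable group $G$ bi-Lipschitzly embeds into $L_1$ if and only if $G$ is virtually cyclic. The answer is the same for embeddings into noncommutative $L_1$-spaces, Banach lattices of finite cotype, and metric spaces of negative type. In particular, the planar lamplighter group does not embed into the trace class, and we show that the trace class distortion of the lamplighter graph over the $n\times n$ grid is of order $\log n$. The proofs rest on the rigidity of almost isometric Hamming cubes in these spaces. An application is a characterization of finite cotype for Banach lattices in terms of a single lamplighter group.

## 1. Introduction

Let $X$ be a connected graph. A vertex of the *lamplighter graph* $\operatorname{La}(X)$ is a pair $(A,x)$, where $A\subset X$ is the finite set of lamps that are lit and $x\in X$ is the position of the lamplighter. In one step the lamplighter either crosses an edge of $X$ or switches the lamp at $x$. If $X$ is a Cayley graph of a finitely generated group $G$, then $\operatorname{La}(X)$ is a Cayley graph of the wreath product $\mathbb Z_2\wr G$. Distances in $\operatorname{La}(X)$ are given by travelling salesman tours, so a bi-Lipschitz embedding into a Banach space is a way of linearizing the Travelling Salesman Problem on $X$.

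The known embeddings into $L_1$ come from trees. Naor and Peres [NP08] embedded $\mathbb Z_2\wr\mathbb Z$, and Cornulier, Stalder and Valette [CSV] treated lamplighters over free groups. Baudier, Motakis, Schlumprecht and Zsák handled all trees [BMSZ21], and then all spaces that embed stochastically into trees [BMSZ22]. By work of Gartland [Gar], the latter class contains the hyperbolic groups. Lamplighter graphs have also been used to characterize superreflexivity and nontrivial type [OR, BMSZ21].

Naor and Peres [NP11] asked whether the planar lamplighter group $\mathbb Z_2\wr\mathbb Z^2$ embeds into $L_1$. Antonelli, Caputo, Cavallucci, Nalon, Naor and Wald [ACCNNW] recently showed that it does not. They proved that this group is not even bi-Lipschitz equivalent to a space of *negative type*, *i.e.,* a metric space $(M,d)$ such that $(M,\sqrt d)$ is isometric to a subset of a Hilbert space. They also found the sharp order $\log n$ of the distortion over the discrete torus, and pointed out that their proof gives further examples.

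That proof is a Fourier computation for Hilbert space valued maps, and it leaves open which Banach spaces can contain such groups. The group $\mathbb Z_2\wr\mathbb Z^2$ contains the Hamming cubes with bounded distortion [GRR], which rules out spaces of nontrivial type. On the other hand, it embeds into every space without finite cotype. The classical spaces between these two extremes include the trace class $S_1$, which does not bi-Lipschitzly embed into $L_1$ (see [NPS]), and lattices such as $\ell_q(\ell_1)$. Our first main result covers these targets and all amenable base groups. By a *noncommutative $L_1$-space* we mean the predual $\mathcal M_*$ of an arbitrary von Neumann algebra $\mathcal M$.

**Theorem A.** *Let $G$ be a finitely generated amenable group. The following assertions are equivalent.*

1. *$G$ is virtually cyclic.*
2. *$\mathbb Z_2\wr G$ bi-Lipschitzly embeds into $\ell_1$.*
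3. *$\mathbb Z_2\wr G$ is bi-Lipschitz equivalent to a metric space of negative type.*
4. *$\mathbb Z_2\wr G$ bi-Lipschitzly embeds into a noncommutative $L_1$-space.*
5. *$\mathbb Z_2\wr G$ bi-Lipschitzly embeds into a Banach lattice of finite cotype.*
6. *$\mathbb Z_2\wr G$ bi-Lipschitzly embeds into $L_1(Z)$ for some superreflexive Banach space $Z$.*

The theorem applies, for instance, to $G=\mathbb Z_2\wr\mathbb Z$, to the solvable Baumslag–Solitar groups, and to all groups of intermediate growth. For every nontrivial finitely generated group $H$, the group $H\wr G$ contains an isometric copy of $\mathbb Z_2\wr G$. So the obstructions hold for arbitrary lamp groups.

Our second main result is quantitative. We write $c_Y(M)$ for the infimum of the distortions of embeddings of $M$ into $Y$, and $[n]^2$ for the grid graph on $\{0,\dots,n-1\}^2$.

**Theorem B.** *There is a universal constant $c>0$ such that*
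$$c_{\mathcal M_*}\big(\operatorname{La}([n]^2)\big)\ge c\log n$$
*for every von Neumann algebra $\mathcal M$ and every $n\ge2$. If $\mathcal M$ is infinite-dimensional, this bound is sharp up to a universal factor. In particular, $c_{S_1}(\operatorname{La}([n]^2))\asymp\log n$.*

Theorem A has two further consequences. The first adds cotype to the list of properties that lamplighter graphs detect, within the class of lattices. The second concerns groups that need not be amenable.

**Corollary C.** *A Banach lattice has finite cotype if and only if it contains no bi-Lipschitz copy of $\mathbb Z_2\wr\mathbb Z^2$. Here $\mathbb Z^2$ can be replaced by any finitely generated amenable group that is not virtually cyclic.*

**Corollary D.** *Let $G$ be a finitely presented group whose Dehn function is at most quadratic, for example a CAT(0) or automatic group. Then each of assertions 2–6 of Theorem A holds if and only if $G$ is hyperbolic.*

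We follow [ACCNNW] in keeping the lamplighter fixed and resampling the lamps on lines. Their use of lines was in turn inspired by [GO]. We replace the Fourier computation by a differentiation argument in the spirit of [CK, LR]. The displacement per unit length can only decrease as more lines are resampled, so at some scale it is almost constant. At that scale the embedding produces almost isometric Hamming cubes, and we show that this is incompatible with the cost of sparse sets of lamps.

It is well known that almost isometric copies of $\ell_1$ in a predual are almost orthogonally supported; see [Pf], and [RV] for related estimates in $S_1$. We need two specific inequalities of this kind, which are proved in Sections 3 and 4. Section 5 uses the derivative formula for the noise semigroup that underlies [IVV].

## 2. Preliminaries on lamplighter graphs

### 2.1. The cost of a set of lamps

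Let $\operatorname{tsp}_X(x,B,y)$ be the length of a shortest walk from $x$ to $y$ that visits all of $B$. We use three facts from [BMSZ21].

- The distance between $(A,x)$ and $(B,y)$ in $\operatorname{La}(X)$ is $\operatorname{tsp}_X(x,A\triangle B,y)+|A\triangle B|$.
- The lamplighter graph over a countable tree bi-Lipschitzly embeds into $\ell_1$.
- If $X$ embeds into a graph $X'$ with distortion $K$, then $\operatorname{La}(X)$ embeds into $\operatorname{La}(X')$ with distortion at most $3K$.

Fix a vertex $o\in X$. The *cost* of a finite set $B\subset X$ is
$$\sigma(B)=\operatorname{tsp}_X(o,B,o)+|B|.$$
Thus $(A,o)$ and $(A',o)$ are at distance $\sigma(A\triangle A')$. The function $\sigma$ is monotone and subadditive. If $B$ contains $N$ points at mutual distance at least $r$, then
$$\sigma(B)\ge r(N-1).\tag{1}$$

### 2.2. Resampling

Let $V\subset X$ be finite. Let $\Gamma$ be the group of all subsets of $V$ under symmetric difference, written additively. For $B\subset V$ we denote by $\rho_B$ a uniformly random subset of $B$, and we denote by $w$ a uniformly random element of $\Gamma$. All random choices are independent unless stated otherwise. Note that $\rho_B+\rho_{B'}$ has the law of $\rho_{B\cup B'}$.

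Given a Banach space $Y$ and $F\colon\Gamma\to Y$, put
$$f(B)=\mathbb E\|F(w)-F(w+\rho_B)\|,\qquad \mathcal E_BF(A)=\mathbb E\,F(A+\rho_B),\qquad \|F\|_1=\mathbb E\|F(w)\|.$$
The operators $\mathcal E_B$ are contractions for $\|\cdot\|_1$, and $\mathcal E_B\mathcal E_{B'}=\mathcal E_{B\cup B'}$.

**Lemma 1.** *Let $B,B'\subset V$.*

(i) *We have $f(B\cup B')\le f(B)+f(B')$.*

(ii) *We have $\|F-\mathcal E_BF\|_1\le f(B)$. If $B'\subset B$, then $f(B')\le2\|F-\mathcal E_BF\|_1$.*

(iii) *If $\sigma(A+A')\le\|F(A)-F(A')\|\le D\sigma(A+A')$ for all $A,A'\in\Gamma$, then*
$$\tfrac12\sigma(B)\le f(B)\le D\sigma(B).\tag{2}$$

*Proof.* Part (i) is the triangle inequality. The first assertion of (ii) is Jensen's inequality. The second holds because $\mathcal E_BF$ takes the same value at $w$ and at $w+\rho_{B'}$. The upper bound in (iii) follows from the monotonicity of $\sigma$. For the lower bound, note that $\sigma(B)\le\sigma(\rho_B)+\sigma(B\setminus\rho_B)$, and the two terms have the same law. ∎

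If $\varphi\colon\operatorname{La}(X)\to Y$ has distortion at most $D$, then after scaling, $F(A)=\varphi(A,o)$ satisfies the hypothesis of (iii).

## 3. The lamplighter graph over a grid

### 3.1. Three-dimensional cubes in noncommutative $L_1$-spaces

Let $\mathcal M$ be a von Neumann algebra and $x\in\mathcal M_*$. There is a contraction $u\in\mathcal M$ with $x(u)=\|x\|$. By polar decomposition and the GNS construction, there are vectors $\xi,\zeta$ in a representation of $\mathcal M$ such that
$$x(a)=\langle a\xi,\zeta\rangle\quad(a\in\mathcal M),\qquad\|\xi\|^2=\|\zeta\|^2=\|x\|.\tag{3}$$
In what follows, $\varepsilon=(\varepsilon_1,\dots,\varepsilon_L)$ is uniformly distributed on $\{-1,1\}^L$.

**Lemma 2.** *Let $u(\varepsilon)$, $\varepsilon\in\{-1,1\}^L$, be contractions in $\mathcal M$. Set*
$$u_j=\mathbb E\,\varepsilon_ju(\varepsilon),\qquad p_j=u_j^*u_j,\qquad q_j=u_ju_j^*.$$
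*Then $\sum_jp_j\le1$ and $\sum_jq_j\le1$. Moreover, let $x$ be as in (3), let $1\le i\le L$, and put $\delta=\|x\|-\operatorname{Re}x(u_i)$. Then*
$$\|\xi-p_i\xi\|^2\le8\delta,\qquad\sum_{j\ne i}\|p_j\xi\|^2\le2\delta,$$
*and the same estimates hold with $q_j,\zeta$ in place of $p_j,\xi$.*

*Proof.* By Bessel's inequality, $\sum_j\|u_jh\|^2\le\mathbb E\|u(\varepsilon)h\|^2\le\|h\|^2$ for every vector $h$. The same holds for the adjoints, which proves the first claim. Next,
$$\mathbb E\|u(\varepsilon)\xi-\varepsilon_i\zeta\|^2\le2\|x\|-2\operatorname{Re}\langle u_i\xi,\zeta\rangle=2\delta.$$
Bessel's inequality, applied to this function and to its counterpart $u(\varepsilon)^*\zeta-\varepsilon_i\xi$, gives
$$\|u_i\xi-\zeta\|^2+\sum_{j\ne i}\|u_j\xi\|^2\le2\delta,\qquad\|u_i^*\zeta-\xi\|^2+\sum_{j\ne i}\|u_j^*\zeta\|^2\le2\delta.$$
Now use $\|p_j\xi\|\le\|u_j\xi\|$ and $\|p_i\xi-\xi\|\le\|u_i\xi-\zeta\|+\|u_i^*\zeta-\xi\|$. The estimates for $q_j$ are symmetric. ∎

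**Proposition 3.** *Let $Q\colon\{-1,1\}^3\to\mathcal M_*$. Let $\mathcal D$ be the sum of the lengths of the twelve edges of $Q$ minus the sum of the lengths of its four main diagonals. Then*
$$\Big\|\sum_\varepsilon\varepsilon_1\varepsilon_2\varepsilon_3\,Q(\varepsilon)\Big\|\le243\,\mathcal D.$$

*Proof.* Choose a contraction $u(\varepsilon)$ that norms $Q(\varepsilon)-Q(-\varepsilon)$, and define $u_j,p_j,q_j$ as in Lemma 2. For an edge $e$ in direction $i(e)$, let $x_e$ be the increment of $Q$ along $e$ in the positive direction. Put
$$\delta(e,\varepsilon)=\|x_e\|-\varepsilon_{i(e)}\operatorname{Re}x_e(u(\varepsilon))\ge0,\qquad\delta_e=\mathbb E\,\delta(e,\varepsilon)=\|x_e\|-\operatorname{Re}x_e(u_{i(e)}).$$
Let $\pi(e,\varepsilon)$ be the proportion of the six shortest paths from $-\varepsilon$ to $\varepsilon$ that use $e$. It equals $\frac13$ or $\frac16$, and its mean over $\varepsilon$ is $\frac14$. Summing increments along these paths gives
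$$\|Q(\varepsilon)-Q(-\varepsilon)\|=\sum_e\pi(e,\varepsilon)\big(\|x_e\|-\delta(e,\varepsilon)\big).$$
Averaging over $\varepsilon$, we obtain $\frac14\mathcal D\ge\frac16\sum_e\delta_e$, that is, $\sum_e\delta_e\le\frac32\mathcal D$.

Set $(a_1,a_2,a_3)=(p_1,p_2,1-p_1-p_2)$ and $(b_1,b_2,b_3)=(q_1,q_2,1-q_1-q_2)$. Let $\xi_e,\zeta_e$ represent $x_e$ as in (3). By Lemma 2,
$$\|a_j\xi_e\|\le3\sqrt{2\delta_e}\quad\text{and}\quad\|b_j\zeta_e\|\le3\sqrt{2\delta_e}\qquad\text{whenever }j\ne i(e).$$

Let $T$ be the functional whose norm we are estimating, and let $v\in\mathcal M$ be a contraction. Given $j,k\in\{1,2,3\}$, choose $i\notin\{j,k\}$. Since $T$ is a signed sum of the four increments in direction $i$,
$$|T(b_kva_j)|\le\sum_{i(e)=i}\|a_j\xi_e\|\,\|b_k\zeta_e\|\le18\sum_e\delta_e\le27\mathcal D.$$
As $v=\sum_{j,k}b_kva_j$, it follows that $|T(v)|\le243\mathcal D$. ∎

*Remark.* The third dimension is needed. In $S_1$, consider the square $\varepsilon_1e_{11}+\varepsilon_2e_{22}+t\varepsilon_1\varepsilon_2e_{12}$. Its mixed difference has norm $4t$, while its edges exceed its diagonals only by $O(t^2)$.

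**Proposition 4.** *Let $F\colon\Gamma\to\mathcal M_*$ and $U_1,U_2,U_3\subset V$. For every $B\subset U_1\cap U_2\cap U_3$ we have*
$$f(U_1\cup U_2\cup U_3)+\tfrac1{3888}f(B)\le f(U_1)+f(U_2)+f(U_3).$$

*Proof.* Let $g_i=\rho_{U_i}$, and apply Proposition 3 to $Q(\varepsilon)=F\big(w+\sum_{\varepsilon_i=-1}g_i\big)$. We have
$$\mathbb E\mathcal D=4\Big(\sum_if(U_i)-f(U_1\cup U_2\cup U_3)\Big).$$
The average of the third mixed difference of $Q$ over $g_1,g_2,g_3$ is $H(w)$, where $H=\prod_i(1-\mathcal E_{U_i})F$. Hence $\|H\|_1\le243\,\mathbb E\mathcal D$. Since $(1-\mathcal E_B)\mathcal E_{U_i}=0$, we have $(1-\mathcal E_B)H=(1-\mathcal E_B)F$. Lemma 1(ii) now gives $f(B)\le4\|H\|_1$. ∎

### 3.2. Families of lines in the grid

*Proof of Theorem B.* Every lamplighter graph over an $N$-vertex graph embeds into $L_1$ with distortion $O(\log N)$ [BMSZ22]. Every infinite-dimensional predual contains $\ell_1$ isometrically. This gives the upper bound.

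For the lower bound we may pass to a subgrid and assume that $n=3^k$ with $k\ge2$. Take $V=[n]^2$ and $o=(0,0)$. Let $F$ come from an embedding of distortion at most $D$, so that (2) holds. For $r\in\{1,3,\dots,n/3\}$ and $a,b\in\mathbb Z$, put
$$U_r(a,b)=\{(x,y)\in V:\ x\equiv a\ \text{ or }\ y\equiv b\ \text{ or }\ x+y\equiv a+b\pmod r\},$$
and let $\phi(r)=\max_{a,b}f(U_r(a,b))$.

Suppose that $r\le n/9$. Then $U_r(a,b)$ is the union of the three sets $U_{3r}(a+ir,b+ir)$, $i=0,1,2$. Each of them contains
$$B=\{(x,y)\in V:\ x\equiv a\ \text{ and }\ y\equiv b+r\pmod{3r}\}.$$
Indeed, for $i=0$ the first congruence is satisfied, for $i=1$ the second, and for $i=2$ the third, since $4r\equiv r\pmod{3r}$.

The set $B$ consists of $(n/3r)^2\ge9$ points at mutual distance at least $3r$. By (1) and (2), $f(B)\ge n^2/(7r)$. Proposition 4 therefore yields
$$r\phi(r)+\frac{n^2}{7\cdot3888}\le3r\,\phi(3r).$$
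Summing over the $k-1$ admissible values of $r$, we get
$$\frac{(k-1)n^2}{7\cdot3888}\le\frac n3\,\phi(n/3).$$
Finally, $U_{n/3}(a,b)$ is a union of at most twelve horizontal, vertical or diagonal segments, each of cost at most $7n$. Hence $\phi(n/3)\le84Dn$, and so $D\ge10^{-6}(k-1)$. ∎

## 4. Rigid norms

The previous proof relies on the way lines cross in the plane. For general groups we need an inequality that involves arbitrarily many vectors, with constants independent of their number.

Given $x_1,x_1',\dots,x_L,x_L'$ in a Banach space, write
$$y_i=x_i-x_i',\qquad S=\sum_i\big(\|x_i\|+\|x_i'\|\big),\qquad\Delta=S-\mathbb E\Big\|\sum_i\varepsilon_i(x_i+x_i')\Big\|.$$
We call the norm *rigid* if for every $\eta>0$ there is $C\ge1$ such that, for all $L$ and all such vectors,
$$\sum_i\|y_i\|\le C\Big\|\sum_iy_i\Big\|+C\Delta+\eta S.\tag{4}$$
In $L_1$ the meaning is clear. If $\Delta=0$, then pairs with different indices have disjoint supports, so there is no cancellation among the $y_i$.

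**Proposition 5.** *The norm of every noncommutative $L_1$-space is rigid.*

*Proof.* Choose a contraction $u(\varepsilon)$ that norms $\sum_i\varepsilon_i(x_i+x_i')$, and use the notation of Lemma 2. Each of the functionals $x_i,x_i'$ has a defect $\delta$ with respect to $u_i$, and these $2L$ defects add up to $\Delta$.

Choose contractions $v_j$ with $y_j(v_j)=\|y_j\|$, and put $v=\sum_jq_jv_jp_j$. Since $\sum p_j^2\le1$ and $\sum q_j^2\le1$, the Cauchy–Schwarz inequality shows that $\|v\|\le1$. If $x$ is $x_i$ or $x_i'$, represented as in (3), then Lemma 2 gives
$$|x(v)-x(v_i)|\le\sum_{j\ne i}\|p_j\xi\|\,\|q_j\zeta\|+\big|\langle v_ip_i\xi,q_i\zeta\rangle-\langle v_i\xi,\zeta\rangle\big|\le2\delta+2\sqrt{8\delta\|x\|}.$$
Summing over the $2L$ functionals, we obtain
$$\sum_i\|y_i\|\le\Big\|\sum_iy_i\Big\|+2\Delta+2\sqrt{8\Delta S}\le\Big\|\sum_iy_i\Big\|+(2+8/\eta)\Delta+\eta S.\qquad∎$$

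The other two classes of targets are handled by the following lemma.

**Lemma 6.** *Let $Z$ be a normed space, and let $0<\theta\le1$ be such that $\|a+b\|+\|a-b\|\le4-2\theta$ for all $a,b$ in the unit ball. Suppose that $\|y_i\|,\|z_i\|\le s_i$ for $1\le i\le L$, and put $s=\sum s_i$. Then*
$$\sum_i\|y_i\|\le\Big\|\sum_iy_i\Big\|+\frac4\theta\Big(s-\mathbb E\Big\|\sum_i\varepsilon_iz_i\Big\|\Big).$$

*Proof.* Let $m=\max s_i$. Separating an index at which this maximum is attained gives $\sum\|y_i\|\le\|\sum y_i\|+2(s-m)$. We may assume that $s>m$.

Distribute the indices greedily into two groups, so that the corresponding sums $\alpha\ge\beta$ of the $s_i$ differ by at most $m$. Then $\beta\ge(s-m)/2$. The two partial sums of $\sum\varepsilon_iz_i$ have the form $\alpha a$ and $\beta b$, with $a,b$ in the unit ball. We have
$$\tfrac12\big(\|\alpha a+\beta b\|+\|\alpha a-\beta b\|\big)\le(\alpha-\beta)+(2-\theta)\beta=s-\theta\beta.$$
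Reversing the signs in one group does not change the law of $\varepsilon$. Hence $s-\mathbb E\|\sum\varepsilon_iz_i\|\ge\theta(s-m)/2$. ∎

**Proposition 7.** *The following spaces have an equivalent rigid norm:*

(i) *$L_1(Z)$, where $Z$ is superreflexive;*

(ii) *every Banach lattice of finite cotype.*

*Proof.* (i) By Enflo's theorem [En] we may assume that $Z$ is uniformly convex, so that Lemma 6 applies for some $\theta>0$. Use it pointwise with $z_i=x_i+x_i'$ and $s_i=\|x_i\|+\|x_i'\|$, and integrate.

(ii) Such a lattice is $q$-concave for some $q<\infty$, and it has an equivalent lattice norm with $q$-concavity constant $1$ [LT, Sections 1.d and 1.f]. For this norm, $\|y\|^q+\|x-y\|^q\le\|x\|^q$ whenever $0\le y\le x$. By considering the cases $\|y\|\le\eta\|x\|$ and $\|y\|>\eta\|x\|$, we deduce that
$$\|y\|\le\eta\|x\|+K_\eta\big(\|x\|-\|x-y\|\big)\qquad(0\le y\le x),\tag{5}$$
where $0<\eta<1$ and $K_\eta=q\eta^{-q}$.

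Put $s_i=|x_i|+|x_i'|$, $s=\sum s_i$ and $T_\varepsilon=\sum\varepsilon_i(x_i+x_i')$. Since $|T_\varepsilon|\le s$, we have $S-\Delta\le\|s\|\le S$. Let $g$ be a positive functional of norm one with $g(s)=\|s\|$. Apply (5) to $|y_i|\le s_i$, bound $\|s_i-|y_i|\|$ from below by $g(s_i)-g(|y_i|)$, and sum over $i$. This gives
$$\sum_i\|y_i\|\le\eta S+K_\eta\Delta+K_\eta\,g\Big(\sum_i|y_i|\Big).$$
Lemma 6 holds for $Z=\mathbb R$ with $\theta=1$. By the functional calculus for Banach lattices, it follows that
$$\sum_i|y_i|\le\Big|\sum_iy_i\Big|+4\,\mathbb E\big(s-|T_\varepsilon|\big).$$
Applying (5) with parameter $\eta'$ to $0\le s-|T_\varepsilon|\le s$, we get $\mathbb E\|s-|T_\varepsilon|\|\le\eta'S+K_{\eta'}\Delta$. With $\eta'=\eta/(4K_\eta)$, these three estimates give (4) with $2\eta$ in place of $\eta$. ∎

## 5. Hereditary additivity

The next result says that if $f$ is almost additive on a family of sets, then it is additive up to a constant factor on any family of their subsets. No disjointness is assumed.

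**Proposition 8.** *Let $Y$ have a rigid norm. For every $\eta>0$ there is $C\ge1$ with the following property. Let $V$ be any finite set, let $F\colon\Gamma\to Y$, and let $B_i\subset U_i\subset V$ for $1\le i\le L$. Put $B=\bigcup B_i$, $U=\bigcup U_i$ and $\Sigma=\sum f(U_i)$. Then*
$$\sum_if(B_i)\le Cf(B)+C\big(\Sigma-f(U)\big)+\eta\Sigma.\tag{6}$$

*Proof.* Set $\Delta_0=\Sigma-f(U)+2f(B)$. Let $\bar F=\mathcal E_BF$, $g_i=\rho_{U_i}$ and
$$a_i=\bar F(w)-\bar F(w+g_i).$$
Then $\mathbb E\|a_i\|\le f(U_i)$.

*Step 1: biased signs.* For $0\le t\le1$, let $\varepsilon_i^t$ be independent signs that equal $-1$ with probability $t$. Put $\Theta(t)=\mathbb E\|\sum_i\varepsilon_i^ta_i\|$, so that $\Theta(t)\le\Sigma$.

Fix $z\in\Gamma$ and the $g_i$ for the moment, and write $z^t=z+\sum_{\varepsilon_j^t=-1}g_j$. The vector $\varepsilon_i^t\big(\bar F(z^t)-\bar F(z^t+g_i)\big)$ is the value of $\bar F$ with $g_i$ left out of $z^t$, minus the value with $g_i$ included. Differentiating the polynomial $t\mapsto\mathbb E\bar F(z^t)$ therefore gives
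$$\bar F(z)-\bar F\Big(z+\sum_ig_i\Big)=\int_0^1\mathbb E\sum_i\varepsilon_i^t\big(\bar F(z^t)-\bar F(z^t+g_i)\big)\,dt.$$
Now take norms, and average over the $g_i$ and over a uniform $z$. The point $z^t$ is then uniform and independent of the $g_i$ and the signs. Using Lemma 1(ii), we obtain
$$\int_0^1\Theta(t)\,dt\ge f(U)-2\|F-\bar F\|_1\ge\Sigma-\Delta_0.$$
Hence $\Theta(t)\ge\Sigma-2\Delta_0$ for some $t\in[\frac14,\frac34]$.

*Step 2: symmetric signs.* Let $I$ be a uniformly random subset of $\{1,\dots,L\}$. We can realize $\varepsilon_i^t$ as a symmetric sign $\varepsilon_i$ when $i\in I$, and otherwise as a sign that equals $-1$ with probability $2t-\frac12$. The indices outside $I$ contribute at most $\Sigma/2$ to $\Theta(t)$, so
$$\mathbb E\Big\|\sum_{i\in I}\varepsilon_ia_i\Big\|\ge\tfrac12\Sigma-2\Delta_0.\tag{7}$$

*Step 3: a path inside $B$.* Let $h_i=\rho_{B_i}$ and $w_i=w+\sum_{j\in I,\,j<i}h_j$. For $i\in I$ define
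$$x_i=F(w_i)-F(w_i+g_i),\qquad x_i'=F(w_i+h_i)-F(w_i+g_i).$$
Since $B_i\subset U_i$, the set $g_i+h_i$ has the law of $\rho_{U_i}$. So, conditionally on $I$,
$$\mathbb E\|x_i\|=\mathbb E\|x_i'\|=f(U_i),\qquad\mathbb E\|x_i-x_i'\|=f(B_i).$$
Thus the quantity $S$ attached to the family $(x_i,x_i')_{i\in I}$ has mean $\Sigma$. The differences telescope:
$$\sum_{i\in I}(x_i-x_i')=F(w)-F\Big(w+\sum_{i\in I}h_i\Big).$$
By Lemma 1(ii), the mean norm of this vector is at most $2f(B)$.

Every $h_j$ is contained in $B$. Hence averaging over $w\cap B$, with all other choices fixed, sends both $x_i$ and $x_i'$ to $a_i$. By Jensen's inequality and (7),
$$\mathbb E\Big\|\sum_{i\in I}\varepsilon_i(x_i+x_i')\Big\|\ge\Sigma-4\Delta_0.$$
Thus the quantity $\Delta$ attached to our family has mean at most $4\Delta_0$. Taking expectations in (4), we get
$$\tfrac12\sum_if(B_i)\le2Cf(B)+4C\Delta_0+\eta\Sigma.$$
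This is (6), after renaming the constants. ∎

*Remark.* For spaces of negative type the argument is shorter. Let $F$ take values in a Hilbert space, and define $f(B)=\mathbb E\|F(w)-F(w+\rho_B)\|^2$. In terms of Walsh coefficients,
$$f(B)=2\sum_{A\cap B\ne\emptyset}\|\widehat F(A)\|^2.$$
A set $A$ meets at least as many of the $U_i$ as of the $B_i$. It follows that $\sum f(B_i)-f(B)\le\Sigma-f(U)$, so (6) holds with $C=1$. Parts (i) and (iii) of Lemma 1 also remain valid, with squared norms in the hypothesis of (iii).

## 6. Lamplighter graphs over amenable groups

### 6.1. An obstruction for general graphs

Let $k\in\mathbb N$ and $0<\tau<1$. A *$(k,\tau)$-system* in a graph $X$ consists of:

- a base vertex $o$ and a number $\ell>0$;
- positive integers $m_1,\dots,m_{k+1}$, each dividing the next;
- a random tuple $(P,P^1,\dots,P^k)$ of subsets of a finite set $V\subset X$, with $P^j\subset P$.

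Write $P[m]$ and $P^j[m]$ for the unions of the corresponding sets over $m$ independent copies of the tuple. We require that, for $1\le j\le k$,

(a) $\mathbb E\,\sigma(P[m_1])\le100\,m_1\ell$;

(b) $\mathbb E\,\sigma(P^j[m_j])\ge\frac14m_j\ell$;

(c) $\mathbb E\,\sigma(P^j[m_{j+1}])\le\tau\,m_{j+1}\ell$.

One should think of $P$ as a random line of length $\ell$, and of $P^j$ as a dotted version of it. A few dotted lines cost as much as the full lines, whereas many of them are much cheaper.

**Proposition 9.** *Let $Y$ have a rigid norm and let $D\ge1$. There are $k$ and $\tau$ such that, whenever $X$ has a $(k,\tau)$-system, the finite subset $\{(A,o):A\subset V\}$ of $\operatorname{La}(X)$ does not embed into $Y$ with distortion at most $D$. The same is true for embeddings into spaces of negative type.*

*Proof.* Let $C$ be given by Proposition 8 for $\eta=1/(3200D)$. Take $\tau=1/(32CD)$ and $k>1600CD$. Suppose that there is such an embedding, so that (2) holds, and set
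$$\psi_j=\frac{\mathbb Ef(P[m_j])}{m_j\ell}.$$
By Lemma 1(i) and (a), we have $0\le\psi_{k+1}\le\dots\le\psi_1\le100D$.

Fix $j\le k$, and split $m_{j+1}$ independent copies of the tuple into blocks of size $m_j$. Let $U_i$ and $B_i$ be the unions of the sets $P$ and $P^j$, respectively, in the $i$th block. Take expectations in (6) and divide by $m_{j+1}\ell$. By (2), (b) and (c),
$$\tfrac18\le CD\tau+C(\psi_j-\psi_{j+1})+\eta\psi_j\le\tfrac1{16}+C(\psi_j-\psi_{j+1}).$$
Summing over $j$ gives $\psi_1\ge k/(16C)>100D$, a contradiction. The remark after Proposition 8 shows that the same proof works for negative type. ∎

### 6.2. Dotted geodesics in Følner sets

**Proposition 10.** *Let $G$ be a finitely generated amenable group that is not virtually cyclic. Then every Cayley graph of $G$ has a $(k,\tau)$-system for all $k$ and $\tau$.*

*Proof.* Let $v(r)$ be the cardinality of a closed ball of radius $r$, and put $h(r)=r/v(r)$. A group that is not virtually cyclic has at least quadratic growth [WD], so $h(r)\to0$.

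*Choice of parameters.* Put $r_{k+1}=1$. For $j=k,\dots,1$, first choose $R_j\in\mathbb N$ and then a power of two $r_j\ge r_{j+1}$ such that
$$160\,h(R_j)\le\tau h(r_{j+1}),\qquad10R_j\le\tau r_j,\qquad h(r_j)\le\tfrac12h(r_{j+1}).$$
Let $\ell=r_1$.

By amenability, there are finite sets whose edge boundary is arbitrarily small relative to their size. Passing to a suitable component, we may take them connected, and their size necessarily tends to infinity. So there is an arbitrarily large finite connected set $\Omega\subset G$ whose $2\ell$-neighbourhood has at most $2|\Omega|$ points. If $\Omega$ is large enough, there are powers of two $m_j\ge4$ with
$$\tfrac14|\Omega|\,h(r_j)<m_j\ell\le\tfrac12|\Omega|\,h(r_j)\qquad(1\le j\le k+1).\tag{8}$$
These numbers increase with $j$, so each divides the next.

Fix $o\in\Omega$, and let $V$ be the $\ell$-neighbourhood of $\Omega$. Let $\gamma_0,\dots,\gamma_{\ell-1}$ be a geodesic starting at the identity, and let $z$ be uniformly distributed on $\Omega$. Define
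$$P=\{z\gamma_t:0\le t<\ell\},\qquad P^j=\{z\gamma_t:0\le t<\ell,\ r_j\text{ divides }t\}.$$

*A tour of a net.* Let $1\le R\le\ell$ be an integer. Let $\mathcal N\ni o$ be a maximal subset of $V$ whose points are at mutual distance greater than $2R$. The $R$-balls around these points are disjoint, so $|\mathcal N|\le2|\Omega|/v(R)$. Every point of $V$ is within distance $2R$ of $\mathcal N$. Since $V$ is connected, $\mathcal N$ is connected by steps of length at most $4R+1\le5R$. Traversing a spanning tree twice, we obtain a closed walk from $o$ that visits $\mathcal N$ and has length at most $20|\Omega|h(R)$. Adding detours to this walk gives
$$\sigma(B)\le20|\Omega|h(R)+5R|B|\quad(B\subset V),\qquad\sigma(P[m])\le20|\Omega|h(R)+m(4R+3\ell).\tag{9}$$

*Condition (a).* Take $R=\ell=r_1$ in the second estimate of (9). By (8), we get $\sigma(P[m_1])\le87m_1\ell$.

*Condition (b).* The $m_j$ copies of $P^j$ contain $N=m_j\ell/r_j\ge4$ points, counted with multiplicity. Points of the same copy are at distance at least $r_j$ from each other. Each $z\gamma_t$ is uniformly distributed on a set of size $|\Omega|$. So a given point lies within distance $r_j$ of a point of another copy with probability at most $Nv(r_j)/|\Omega|$, which is at most $\frac12$ by (8). The remaining points are at mutual distance at least $r_j$, and (1) gives
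$$\mathbb E\,\sigma(P^j[m_j])\ge r_j(N/2-1)\ge\tfrac14m_j\ell.$$

*Condition (c).* Take $R=R_j$ in the first estimate of (9). By (8) and the choice of $R_j$ and $r_j$,
$$\sigma(P^j[m_{j+1}])\le\tfrac\tau8|\Omega|h(r_{j+1})+5R_j\frac{m_{j+1}\ell}{r_j}\le\tau m_{j+1}\ell.\qquad∎$$

We can now assemble the main theorem.

*Proof of Theorem A.* A virtually cyclic group bi-Lipschitzly embeds into the path $\mathbb Z$. So assertion 1 implies assertion 2, by the facts recalled in Section 2.1. Assertion 2 implies each of 3–6. Indeed, $\ell_1$ has negative type, and it is a predual, a lattice of cotype 2, and a subspace of $L_1$.

Conversely, the Banach spaces in 4–6 have equivalent rigid norms by Propositions 5 and 7. If $G$ is not virtually cyclic, then Propositions 9 and 10 show that each of 3–6 fails. ∎

For the corollaries we use Ostrovskii's theorem [Os]: a locally finite metric space bi-Lipschitzly embeds into a Banach space $Y$ as soon as its finite subsets do so with uniformly bounded distortion.

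*Proof of Corollary C.* One implication is contained in Theorem A. If $Y$ does not have finite cotype, then it contains the spaces $\ell_\infty^n$ uniformly [MP]. Hence it contains all finite metric spaces uniformly, and Ostrovskii's theorem applies. ∎

*Proof of Corollary D.* Suppose that $G$ is hyperbolic. Then $G$ embeds stochastically into $\mathbb R$-trees [Gar], so the finite subsets of $\mathbb Z_2\wr G$ embed uniformly into $L_1$ [BMSZ22]. By Ostrovskii's theorem, assertion 2 holds, and so do 3–6.

Suppose that $G$ is not hyperbolic. Take a closed Riemannian manifold with fundamental group $G$. Its universal cover is quasi-isometric to $G$ and satisfies a quadratic isoperimetric inequality for curves [Br]. Wenger [We, Corollary 1.3 and Proposition 3.1] proved that if such a space is not hyperbolic, then suitable subsets of it, rescaled by factors tending to zero, converge in the Gromov–Hausdorff sense to the unit ball of a normed plane.

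It follows that the grids $[n]^2$ embed into $G$ with bounded distortion. Hence the graphs $\operatorname{La}([n]^2)$ embed into $\mathbb Z_2\wr G$ with bounded distortion. Every finite subset of $\mathbb Z_2\wr\mathbb Z^2$ embeds isometrically into one of these graphs. Propositions 9 and 10, applied to $\mathbb Z^2$, now exclude each of 2–6. ∎

## 7. Conclusions

Rigidity uses more than finite cotype. In both of our main examples it comes from a notion of support, given by the order of a lattice or by the multiplication of a von Neumann algebra. We do not know whether Corollary C extends to arbitrary Banach spaces.

**Problem 11.** *Does $\mathbb Z_2\wr\mathbb Z^2$ bi-Lipschitzly embed into some Banach space of finite cotype?*

Amenability was used only to spread geodesics evenly over a finite set. Theorem A and Corollary D both single out hyperbolic groups, since the amenable hyperbolic groups are the virtually cyclic ones. This suggests the following question.

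**Problem 12.** *Let $G$ be a finitely presented group such that $\mathbb Z_2\wr G$ bi-Lipschitzly embeds into $L_1$. Must $G$ be hyperbolic?*

By Proposition 9, it would be enough to construct $(k,\tau)$-systems, for all $k$ and $\tau$, in every finitely presented group that is not hyperbolic.
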